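\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage{thmtools,thm-restate}
\declaretheorem[numberwithin=section]{theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\DeclareMathOperator\csp{CSP}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Sol{Sol}
\DeclareMathOperator\graph{Gr}
\DeclareMathOperator\id{id}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\rel}[1]{\mathscr{#1}}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\Fam}{\mathcal T_{\alg Q}}

\begin{document}

\title{A Dichotomy for Constraint Satisfaction Problems over Finite Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complexity of the Constraint Satisfaction Problem (CSP) over all finite structures whose signature may contain operations as well as relations. Each such problem is in P or NP-complete, and the borderline is a decidable algebraic condition. This extends the classification of two-element structures by Barto, DeMeo, and Mottet (LICS'21) to all finite domains, and the theorem of Bulatov and Zhuk, which we use, to all finite signatures.

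The main step is to determine, for every finite algebra, the least congruence modulo which there are only polynomially many homomorphisms onto it. On the blocks of this congruence, the term operations have bounded essential arity.

We also prove that counting homomorphisms to a fixed finite structure is in FP or \#P-complete, and we show that the operations of a structure together with the polymorphisms of its relations do not determine the complexity of its CSP.
\end{abstract}

\maketitle

\section{Introduction}

The constraint satisfaction problem over a finite structure $\rel A$, written $\csp(\rel A)$, asks whether a given finite structure $\rel X$ of the same signature has a homomorphism to $\rel A$. For purely relational signatures its complexity is known. Schaefer~\cite{Schaefer} proved that the problem is in P or NP-complete when $\rel A$ has two elements. Feder and Vardi~\cite{FV} conjectured the same for every finite domain, and Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} proved the conjecture.

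Less is known when the signature contains function symbols, so that the input carries total operations given by their tables. Feder, Madelaine, and Stewart~\cite{FMS} showed that structures with unary operations behave like relational ones. Barto, DeMeo, and Mottet~\cite{BDM} began a general study and proved a dichotomy for two-element structures. They also gave sufficient conditions for an algebra to admit only polynomially many homomorphisms into it, which can moreover be listed efficiently. Barto and Mottet~\cite{BM} then characterized these algebras as those in which no subalgebra has a nontrivial strongly abelian congruence. This identifies the structures all of whose expansions are tractable. The classification of CSPs over arbitrary finite structures, and even over finite algebras, is left open in~\cite{BM}.

In this paper we give this classification. We first explain why it does not follow directly from the relational one, and then state the results.

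\subsection{Motivation}

Replacing each operation of $\rel A$ by its graph gives a relational structure $\graph(\rel A)$. The problem $\csp(\rel A)$ is then $\csp(\graph(\rel A))$ restricted to inputs in which certain relations are graphs of total functions. This restriction can make a hard problem easy, because an input with $n$ independent elements may have to contain exponentially many elements generated by them. For instance, a group of order $N$ has only polynomially many homomorphisms to a fixed finite group, whatever further constraints are imposed. It is therefore conceivable that some algebra forces a superpolynomial but subexponential amount of such padding, and in this way yields a problem of intermediate complexity. We show that this does not happen.

\subsection{Arbitrary finite domains}

Call a congruence of a finite algebra \emph{bounded} if there is a number $k$ such that every term operation, restricted to a product of congruence blocks, depends on at most $k$ variables. Every finite structure $\rel B$ has a largest bounded congruence $\nu_B$, which can be computed in polynomial time (Theorem~\ref{thm:nu}). Let $\rel B^{[4]}$ be the substructure of $\rel B^4$ formed by the quadruples whose four entries lie in one block of $\nu_B$. A homomorphism $s$ with domain $\rel B^{[4]}$ is a \emph{Siggers homomorphism} if
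\begin{equation}\label{eq:siggers}
s(a,r,e,a)=s(r,a,r,e)
\end{equation}
whenever $a,r,e$ lie in one block of $\nu_B$. Our main result is the following.

\begin{restatable}{theorem}{dichotomy}\label{thm:dichotomy}
Let $\rel A$ be a finite structure of finite signature.
\begin{itemize}
\item If for every substructure $\rel B$ of $\rel A$ there is a Siggers homomorphism $\rel B^{[4]}\to\rel A$, then $\csp(\rel A)$ is in P.
\item Otherwise, $\csp(\rel A)$ is NP-complete under polynomial-time many-one reductions.
\end{itemize}
\end{restatable}

The condition is decidable, and the known classifications are its two extreme cases. If $\rel A$ has only unary operations, or none, then each $\nu_B$ is the full relation, and the condition says that $\graph(\rel A)$ has a Siggers polymorphism. If each $\nu_B$ is the equality relation, then $\rel B^{[4]}$ is a copy of $\rel B$ and the condition holds whatever the relations are. Only these two cases occur on a two-element domain. The proof of Theorem~\ref{thm:dichotomy} uses the Bulatov--Zhuk theorem as a black box and is otherwise elementary.

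\subsection{Polynomially-many homomorphisms modulo a congruence}

The algorithm first tries all possibilities for the homomorphism modulo $\nu_B$, and then solves a relational CSP inside the blocks. The first stage is polynomial by the next theorem, which also shows that no other congruence does better. For a map $h\colon X\to B$ and a congruence $\alpha$, we write $h/\alpha$ for the map $x\mapsto h(x)/\alpha$.

\begin{restatable}{theorem}{listingthm}\label{thm:listing}
Let $\alg B$ be a finite algebra of finite signature and let $\alpha$ be a congruence of $\alg B$. The following are equivalent:
\begin{enumerate}
\item $\nu_B\subseteq\alpha$;
\item given a finite algebra $\alg X$, one can compute in polynomial time a list of homomorphisms $\alg X\to\alg B/\alpha$ that contains $h/\alpha$ for every surjective homomorphism $h\colon\alg X\to\alg B$;
\item the number of maps $h/\alpha$, where $h\colon\alg X\to\alg B$ is a surjective homomorphism, is bounded by a polynomial in $|X|$.
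\end{enumerate}
\end{restatable}

The case in which $\alpha$ is the equality relation is the subject of~\cite{BM}, where the answer is phrased in terms of strongly abelian congruences and is obtained by tame congruence theory. The general case does not follow by applying that result to $\alg B/\nu_B$. This quotient may admit exponentially many surjective homomorphisms (Example~\ref{ex:quotient}), of which only polynomially many lift to surjections onto $\alg B$. Our proof uses finite semigroups in place of tame congruence theory.

\subsection{Counting}

The same tools apply to the problem $\#\csp(\rel A)$ of computing the number of homomorphisms from a given structure to $\rel A$. They extend the relational counting dichotomy of Bulatov~\cite{BulatovCounting} and of Dyer and Richerby~\cite{DR}.

\begin{restatable}{theorem}{countingthm}\label{thm:counting}
There is a decidable condition on finite structures $\rel A$ of finite signature such that $\#\csp(\rel A)$ is in FP if the condition holds, and is \#P-complete under polynomial-time Turing reductions otherwise.
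\end{restatable}

\subsection{Complexity invariants}

By~\cite[Theorem~1.1]{BDM}, the complexity of $\csp(\rel A)$ is determined by the term operations of $\rel A$ and the partial polymorphisms of its relations. That paper asks whether total polymorphisms would suffice. Unless $\mathrm{P}=\mathrm{NP}$, they do not.

\begin{restatable}{theorem}{invariantthm}\label{thm:invariant}
There are three-element structures $\rel A$ and $\rel A'$ with the same algebraic reduct, whose relational reducts have the same polymorphisms, such that $\csp(\rel A)$ is in P and $\csp(\rel A')$ is NP-complete.
\end{restatable}

\section{Basic definitions}

\subsection{Structures and algebras}

All signatures are finite. Function symbols may be nullary, and relation symbols have positive arity. Structures are finite, and they are nonempty except that relational instances are allowed to be empty. An \emph{algebra} is a structure without relation symbols. A structure $\rel B$ has domain $B$. Forgetting its relations gives the \emph{algebraic reduct} $\alg B$, and forgetting its operations gives the \emph{relational reduct}.

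A \emph{homomorphism} is a map that commutes with the operations and preserves the relations. The set of homomorphisms from $\rel X$ to $\rel A$ is $\Hom(\rel X,\rel A)$. A \emph{substructure} is a nonempty subset closed under the operations, with the induced operations and relations. Powers $\rel B^n$ are defined coordinatewise, and a \emph{polymorphism} of a relational structure $\rel R$ is a homomorphism $\rel R^n\to\rel R$.

The relational structure $\graph(\rel A)$ has domain $A$, the relations of $\rel A$, and the relation $G_f=\{(\mbf a,f^{\rel A}(\mbf a))\mid \mbf a\in A^r\}$ for each $r$-ary function symbol $f$. We have $\Hom(\rel X,\rel A)=\Hom(\graph(\rel X),\graph(\rel A))$.

\subsection{Terms and congruences}

A term $t$ induces a \emph{term operation} $t^{\alg B}$ of an algebra $\alg B$. Substituting elements of $B$ for some of its variables gives a \emph{polynomial operation}. A \emph{congruence} is an equivalence relation preserved by the operations or, equivalently, by the unary polynomial operations. Its classes are called \emph{blocks}. The equality relation and the full relation on $B$ are denoted by $0_B$ and $1_B$.

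A function on $D_1\times\dots\times D_n$ \emph{depends on} its $i$th variable if it takes different values on two tuples that differ only in position $i$. Its value is determined by the variables on which it depends.

\subsection{Constraint satisfaction problems}

The inputs of $\csp(\rel A)$ and $\#\csp(\rel A)$ are given by listing their elements, the tuples of their relations, and the full tables of their operations. Clearly $\csp(\rel A)$ is in NP and $\#\csp(\rel A)$ is in \#P. A \emph{Siggers polymorphism} is a $4$-ary polymorphism satisfying~\eqref{eq:siggers} for all $a,r,e$.

We use two results on relational structures. The hardness part of the first comes from~\cite{BJK}, and the form of its condition from~\cite{Siggers,KMM}; see also~\cite{BKW}.

\begin{theorem}[\cite{Bulatov,Zhuk}]\label{thm:BZ}
Let $\rel R$ be a finite relational structure. If $\rel R$ has a Siggers polymorphism, then $\csp(\rel R)$ is in P. Otherwise it is NP-complete under polynomial-time many-one reductions.
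\end{theorem}

\begin{theorem}[\cite{BulatovCounting,DR}]\label{thm:BDR}
There is a decidable condition on finite relational structures $\rel R$ such that $\#\csp(\rel R)$ is in FP if the condition holds, and is \#P-complete under polynomial-time Turing reductions otherwise.
\end{theorem}

\section{Bounded congruences}

Kearnes and Kiss~\cite{KK} characterized the finite algebras whose term operations have bounded essential arity as the strongly nilpotent ones. This section gives a version of that characterization for congruences. The idea of comparing \emph{twin} polynomials, which arise from one term by different choices of parameters, is taken from that line of work. We give direct proofs of the statements in the form that we need.

\begin{definition}[Bounded congruence]
A congruence $\theta$ of an algebra $\alg Y$ is \emph{$k$-bounded} if, for every term $t(x_1,\dots,x_n)$ and all $\theta$-blocks $D_1,\dots,D_n$, the restriction of $t^{\alg Y}$ to $D_1\times\dots\times D_n$ depends on at most $k$ variables. It is \emph{bounded} if it is $k$-bounded for some $k$.
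\end{definition}

The same bound then holds for polynomial operations. The restriction of a $k$-bounded congruence to a subalgebra is $k$-bounded.

We define $\nu_B$ in the way that suits the algorithm, and then show that it is the largest bounded congruence.

\begin{definition}[Actions and the congruence $\nu_B$]
An \emph{action} of $\alg B$ is a pair $(U,f)$, where $U\subseteq B$ is nonempty and $f$ is a binary polynomial operation of $\alg B$ with $f(B\times U)\subseteq U$. Put
\[
Z(U,f)=\{a\in B\mid f(a,u)=u\text{ for all }u\in U\}.
\]
We let $(a,b)\in\nu_B$ if $a$ and $b$ belong to exactly the same sets $Z(U,f)$.
\end{definition}

If $(U,f)$ is an action and $p$ is a unary polynomial operation, then $(U,f(p(x),y))$ is an action, and its set $Z$ is $p^{-1}(Z(U,f))$. Hence the equivalence relation $\nu_B$ is a congruence.

Call an ordered pair $(a,b)\in B^2$ \emph{active} if there are distinct $u,v\in B$ and a binary polynomial operation $f$ such that
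\begin{equation}\label{eq:active}
f(a,u)=u,\qquad f(a,v)=v,\qquad f(b,u)=v.
\end{equation}
If $(a,b)\notin\nu_B$, then $(a,b)$ or $(b,a)$ is active. Indeed, if $a\in Z(U,f)$ and $b\notin Z(U,f)$, we take $u\in U$ with $f(b,u)\neq u$ and put $v=f(b,u)$, which lies in $U$.

\begin{lemma}\label{lem:push}
Let $\theta$ be a bounded congruence of $\alg Y$ and let $h\colon\alg Y\to\alg B$ be a surjective homomorphism. If $(y,y')\in\theta$, then $(h(y),h(y'))$ is not active. Consequently $h(\theta)\subseteq\nu_B$.
\end{lemma}
\begin{proof}
Put $a=h(y)$ and $b=h(y')$, and suppose that~\eqref{eq:active} holds. The polynomial operation
\[
p(x_1,\dots,x_n)=f(x_1,f(x_2,\dots,f(x_n,u)\dots))
\]
has value $u$ at $(a,\dots,a)$, and value $v$ when any single argument is changed to $b$. Replacing its parameters by preimages gives a polynomial operation $p'$ of $\alg Y$ with $h(p'(y_1,\dots,y_n))=p(h(y_1),\dots,h(y_n))$. On $(y/\theta)^n$, the operation $p'$ depends on all $n$ variables. For large $n$ this contradicts boundedness. The last claim follows because $\theta$ is symmetric.
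\end{proof}

For sets $E,E'$ of maps $B\to B$, we write $EE'$ for the set of compositions $gg'$ with $g\in E$ and $g'\in E'$. The second half of the next proof is the standard computation in a locally trivial semigroup, see~\cite{Pin}.

\begin{lemma}\label{lem:twins}
Let $t(x_1,\dots,x_n,y)$ be a term, let $D_1,\dots,D_n$ be blocks of $\nu_B$, and let
\[
E=\{t^{\alg B}(\mbf d,\cdot)\mid \mbf d\in D_1\times\dots\times D_n\}.
\]
If $EE=E$, then for $g_1,g_2,g_3\in E$ the composition $g_1g_2g_3$ does not depend on $g_2$.
\end{lemma}
\begin{proof}
We first show that $ewe=e$ whenever $e,w\in E$ and $ee=e$. Write $e=t^{\alg B}(\mbf a,\cdot)$ and $w=t^{\alg B}(\mbf b,\cdot)$ with $\mbf a,\mbf b\in D_1\times\dots\times D_n$. Put $U=e(B)$ and
\begin{align*}
w_j(y)&=t^{\alg B}(b_1,\dots,b_j,a_{j+1},\dots,a_n,y),\\
f_j(x,y)&=e\bigl(t^{\alg B}(b_1,\dots,b_{j-1},x,a_{j+1},\dots,a_n,y)\bigr).
\end{align*}
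Each $(U,f_j)$ is an action, with $f_j(a_j,\cdot)=ew_{j-1}$ and $f_j(b_j,\cdot)=ew_j$. Since $(a_j,b_j)\in\nu_B$, if $ew_{j-1}$ is the identity on $U$, then so is $ew_j$. The map $ew_0=e$ is the identity on $U$. Hence so is $ew_n=ew$, which means that $ewe=e$.

It follows that for idempotents $e,e'\in E$ and any $w\in E$,
\begin{equation}\label{eq:loctriv}
ewe'=ew(e'ee')=(e(we')e)e'=ee'.
\end{equation}

Since $EE=E$, every $g\in E$ is a product of $|E|+1$ elements of $E$. Two nonempty prefixes of this product have the same value $p$, so $p=pw$ for some $w\in E$. Then $p=pe$, where $e$ is an idempotent power of $w$. Thus $g=pep'$ with $p,p'\in E\cup\{\id\}$. Write $g_1=p_1ep_1'$ and $g_3=p_3e'p_3'$ in this way. By~\eqref{eq:loctriv},
\[
g_1g_2g_3=p_1\,e\,(p_1'g_2p_3)\,e'\,p_3'=p_1ee'p_3'.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:nu}
The congruence $\nu_B$ is the largest bounded congruence of $\alg B$. It consists of the pairs $(a,b)$ such that neither $(a,b)$ nor $(b,a)$ is active, and it can be computed from $\alg B$ in polynomial time.
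\end{theorem}
\begin{proof}
We show that $\nu_B$ is bounded. The nonempty sets of maps $B\to B$ form a finite semigroup. By Ramsey's theorem there is an $m$ with the following property. For any $E_1,\dots,E_m$ in this semigroup, there are $0\leq i_0<i_1<i_2<i_3\leq m$ such that the six products $E_{i+1}\cdots E_j$, with $i<j$ in $\{i_0,i_1,i_2,i_3\}$, are all equal to the same set $E$. In particular $EE=E$. Let $r\geq2$ bound the arities of the function symbols. We claim that $\nu_B$ is $r^m$-bounded.

Consider a term $t$ with a block of $\nu_B$ assigned to each variable. We may assume that no variable occurs twice, since identifying variables that range over the same block does not increase the number of variables on which a function depends. Call a variable \emph{essential} if the restriction of $t^{\alg B}$ to the given blocks depends on it. Suppose that there are more than $r^m$ essential variables.

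Walk from the root of $t$ to a leaf, always moving to a child with the largest number of essential variables below it. Call a step \emph{splitting} if some other child also has an essential variable below it. The number of essential variables below the current node changes only in splitting steps, where it drops by a factor of at most $r$, and it ends at $1$. So there are at least $m$ splitting steps. Cutting $t$ after each of the first $m$ of them, we obtain
\[
t=t_1(\mbf x_1,t_2(\mbf x_2,\dots,t_m(\mbf x_m,t'(\mbf x'))\dots)),
\]
where the tuples of variables are pairwise disjoint and each $\mbf x_i$ contains an essential variable.

Let $E_i$ be the set of maps $t_i^{\alg B}(\mbf d,\cdot)$, where $\mbf d$ ranges over the blocks assigned to $\mbf x_i$. Take $i_0,\dots,i_3$ and $E$ as above. As the tuples $\mbf x_i$ are disjoint, $E=E_{i_0+1}\cdots E_{i_1}$ has the form required in Lemma~\ref{lem:twins}. Under any assignment respecting the blocks, the value of $t$ is $g_0g_1g_2g_3(c)$, where $g_\ell\in E$ is the map given by $t_{i_{\ell-1}+1},\dots,t_{i_\ell}$ for $\ell=1,2,3$, and $g_0$ and $c$ come from the outer and inner parts of $t$. The variables in $\mbf x_{i_2}$ affect only $g_2$. By Lemma~\ref{lem:twins} none of them is essential, a contradiction.

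Lemma~\ref{lem:push} with $h=\id$ now shows that $\nu_B$ contains every bounded congruence and contains no active pair. We saw the converse of the latter after~\eqref{eq:active}. Finally, $(a,b)$ is active if and only if, for some $u\neq v$, the triple $(u,v,v)$ lies in the subalgebra of $\alg B^3$ generated by $(a,a,b)$, $(u,v,u)$, and the constant triples. This can be tested in polynomial time.
\end{proof}

\section{Reductions}\label{sec:reductions}

In this section we fix a structure $\rel A$ and a finite algebra $\alg Q$ in the signature of $\alg A$. We describe relational problems that can be encoded in $\csp(\rel A)$ with only polynomial padding. The elements of $Q$ serve as sorts.

\begin{definition}[Families]
Let $\Fam$ be the set of families $T=(T_q)_{q\in Q}$ of nonempty subsets of $A$ such that
\begin{enumerate}
\item[(T1)] $f^{\alg A}(T_{q_1}\times\dots\times T_{q_r})\subseteq T_{f^{\alg Q}(q_1,\dots,q_r)}$ for every function symbol $f$ and all $q_1,\dots,q_r\in Q$;
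\item[(T2)] each $T_q$ is contained in a block of $\nu_C$, where $\alg C$ is the subalgebra of $\alg A$ on $\bigcup_q T_q$.
\end{enumerate}
\end{definition}

The union in (T2) is closed under the operations by (T1). The set $\Fam$ is finite and \emph{closed downwards}: if $T\in\Fam$, and $T'$ satisfies (T1) and $\emptyset\neq T'_q\subseteq T_q$ for all $q$, then $T'\in\Fam$. Indeed, the restriction of $\nu_C$ to a subalgebra $\alg C'$ is bounded, and so is contained in $\nu_{C'}$.

\begin{definition}[Sorted instances]
A \emph{$\alg Q$-sorted instance} is a relational structure $\rel I$ in the signature of $\graph(\rel A)$ together with a map $\sigma\colon I\to Q$. It is \emph{full} if $\sigma$ is surjective. For $T\in\Fam$, let $\Hom_T(\rel I)$ be the set of homomorphisms $d\colon\rel I\to\graph(\rel A)$ with $d(x)\in T_{\sigma(x)}$ for all $x\in I$. Put
\[
\Sol(\rel I)=\bigcup_{T\in\Fam}\Hom_T(\rel I).
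\]
\end{definition}

The sets $\Hom_T(\rel I)$ are the solution sets of an ordinary relational CSP. Let $T^\flat$ be the relational structure on $\{(q,a)\mid q\in Q,\ a\in T_q\}$ with the unary relations $\{q\}\times T_q$ for $q\in Q$, and with the relation
\[
R_{\mbf q}=\{((q_1,a_1),\dots,(q_r,a_r))\mid \mbf a\in R\cap(T_{q_1}\times\dots\times T_{q_r})\}
\]
for each $r$-ary relation $R$ of $\graph(\rel A)$ and each $\mbf q\in Q^r$. Splitting the constraints of a sorted instance $\rel I$ according to sorts gives an instance of $\csp(T^\flat)$ whose solutions correspond bijectively to the members of $\Hom_T(\rel I)$.

Conversely, let $\rel J$ be an instance of $\csp(T^\flat)$. Each constraint prescribes sorts for the elements in it. If some element receives two sorts, we call $\rel J$ \emph{ill-sorted}, and it has no solution. Otherwise, deleting the $j$ elements that occur in no constraint leaves a sorted instance $\rel I$ such that, for every $T\in\Fam$,
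\begin{equation}\label{eq:sorted}
|\Hom(\rel J,T^\flat)|=\Bigl(\sum_{q\in Q}|T_q|\Bigr)^{j}\,|\Hom_T(\rel I)|.
\end{equation}

The next proposition is the source of all our lower bounds. It uses a sorted variant of a free algebra. Free algebras, and a modification of them, are also behind the lower bounds in~\cite{BDM,BM}.

\begin{proposition}\label{prop:realize}
Given a full $\alg Q$-sorted instance $\rel I$, one can compute in polynomial time a structure $\rel X$ in the signature of $\rel A$ and a map $\iota\colon I\to X$ such that $h\mapsto h\iota$ is a bijection from $\Hom(\rel X,\rel A)$ to $\Sol(\rel I)$.
\end{proposition}
\begin{proof}
Fix $k$ such that $\nu_C$ is $k$-bounded for every subalgebra $\alg C$ of $\alg A$. For $T\in\Fam$ put $D_T=\prod_{x\in I}T_{\sigma(x)}$, and let $\Omega=\{(T,d)\mid T\in\Fam,\ d\in D_T\}$. Let $\alg P$ be the subalgebra of $\alg Q\times\alg A^{\Omega}$ generated by the elements
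\[
\hat x=\bigl(\sigma(x),(d(x))_{(T,d)\in\Omega}\bigr),\qquad x\in I.
\]

\emph{The algebra $\alg P$ can be computed in polynomial time.} An element of $P$ consists of some $q\in Q$ and, for each $T\in\Fam$, the restriction of a term operation of $\alg A$ to $D_T$. By (T2), each of these restrictions depends on at most $k$ variables. We represent it by the set of these variables and its table on them. There are at most $(|I|+1)^k|A|^{|A|^k}$ representations for each $T$, so $|P|$ is polynomial in $|I|$. An $r$-ary basic operation can be applied to representations by tabulating a function of at most $rk$ variables for each $T$. Thus we can generate $P$ and its operation tables in polynomial time.

\emph{The kernel $\theta$ of the projection $\alg P\to\alg Q$ is bounded.} By (T1), an element of $P$ with first coordinate $q$ has all its $(T,d)$-coordinates in $T_q$. Take a term $t$ and the $\theta$-blocks over $q_1,\dots,q_n$. For each $T$, the restriction of $t^{\alg A}$ to $T_{q_1}\times\dots\times T_{q_n}$ depends only on a set $J_T$ of at most $k$ variables. The restriction of $t^{\alg P}$ to the given blocks then depends only on the variables in $\bigcup_TJ_T$. So $\theta$ is $k|\Fam|$-bounded.

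\emph{A map $d\colon I\to A$ has the form $x\mapsto h(\hat x)$ for a homomorphism $h\colon\alg P\to\alg A$ if and only if $d\in D_T$ for some $T\in\Fam$.} If $d\in D_T$, take for $h$ the projection to the coordinate $(T,d)$. Conversely, given $h$, let $T_q$ be the image under $h$ of the $\theta$-block over $q$. This set is nonempty because $\rel I$ is full. Condition (T1) holds because $h$ is a homomorphism. Condition (T2) holds by Lemma~\ref{lem:push}, applied to $h$ as a map onto its image. Finally, $h(\hat x)\in T_{\sigma(x)}$ for all $x$.

It remains to impose the constraints of $\rel I$. Let $\gamma$ be the congruence of $\alg P$ generated by the pairs
\[
\bigl(f^{\alg P}(\hat x_1,\dots,\hat x_r),\ \hat x_{r+1}\bigr),\qquad (x_1,\dots,x_{r+1})\in G_f^{\rel I},
\]
over all function symbols $f$. Put $\alg X=\alg P/\gamma$ and $\iota(x)=\hat x/\gamma$, and let $R^{\rel X}=\iota(R^{\rel I})$ for each relation symbol $R$ of $\rel A$. All this is computable in polynomial time. A homomorphism $h\colon\alg P\to\alg A$ induces a homomorphism $\rel X\to\rel A$ exactly when $x\mapsto h(\hat x)$ is a homomorphism $\rel I\to\graph(\rel A)$. So the image of $h\mapsto h\iota$ is $\Sol(\rel I)$. This map is injective because $\iota(I)$ generates $\alg X$.
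\end{proof}

\section{Polynomially-many homomorphisms modulo a congruence}

We now prove Theorem~\ref{thm:listing}. In~\cite{BDM}, homomorphisms to a two-element semilattice are listed by means of principal filters, and homomorphisms to a group by means of small generating sets. The following lemma combines these two arguments.

\begin{lemma}\label{lem:monoid}
Fix a finite monoid $M$. Given a finite set $W$ with a binary operation $*$, one can compute in polynomial time a list of subsets of $W$ that contains $\lambda^{-1}(1)$ for every map $\lambda\colon W\to M$ satisfying $\lambda(w*w')=\lambda(w)\lambda(w')$.
\end{lemma}
\begin{proof}
Every such $\lambda$ factors through the quotient of $(W,*)$ by the congruence generated by the pairs $((x*y)*z,\ x*(y*z))$. This quotient is computable in polynomial time, as in~\cite[Lemma~3.1]{BDM}. So we may assume that $W$ is a semigroup, and we write its operation as juxtaposition.

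For each idempotent $e\in W$, let $H_e$ be the group of invertible elements of the monoid $eWe$. A greedily chosen generating set of $H_e$ has at most $\log_2|W|$ elements, since each new generator at least doubles the subgroup generated. Hence there are at most $|W|^{\log_2|M|}$ monoid homomorphisms $\mu\colon H_e\to M$, and we can find them all in polynomial time. We list the empty set and, for all $e$ and $\mu$, the set
\begin{equation}\label{eq:candidate}
\{w\in W\mid ewe\in H_e\text{ and }\mu(ewe)=1\}.
\end{equation}

Suppose that $N=\lambda^{-1}(1)$ is nonempty. It is a subsemigroup, so it contains an idempotent. Choose an idempotent $e\in N$ with $|eNe|$ minimal. If $e'\in eNe$ is idempotent, then $e'Ne'\subseteq eNe$, and equality holds by minimality. Then $e\in e'Ne'$, so $e=e'e=e'$. Thus $eNe$ is a finite monoid with a single idempotent, that is, a group, and $eNe\subseteq H_e$.

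Let $\mu$ be the restriction of $\lambda$ to $H_e$. Since $\lambda(e)=1$, it is a monoid homomorphism, and $\lambda(ewe)=\lambda(w)$ for all $w\in W$. Therefore $N$ is the set~\eqref{eq:candidate}.
\end{proof}

\listingthm*

\begin{proof}
(1) implies (2). It suffices to treat $\alpha=\nu_B$. Fix an action $(U,f)$. We first compute a list of subsets of $X$ that contains $h^{-1}(Z(U,f))$ for every surjective homomorphism $h\colon\alg X\to\alg B$.

Let $B=\{b_1,\dots,b_m\}$, and fix a term $t$ with $f(x,y)=t^{\alg B}(x,y,b_1,\dots,b_m)$. We do the following for each of the $|X|^m$ maps $c\colon B\to X$. For $x\in X$ and $w\in X^U$, define $x\cdot w\in X^U$ by
\[
(x\cdot w)(u)=t^{\alg X}(x,w(u),c(b_1),\dots,c(b_m)).
\]
Let $w_0=c|_U$, and let $W$ be the least subset of $X^U$ that contains $w_0$ and is closed under the maps $w\mapsto x\cdot w$. It has at most $|X|^m$ elements. By breadth-first search we compute $W$ and, for each $w\in W$, one expression $w=x_1\cdot(x_2\cdots(x_\ell\cdot w_0))$ with $0\leq\ell<|W|$. Using this expression, define
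\[
w*w'=x_1\cdot(x_2\cdots(x_\ell\cdot w'))\qquad(w'\in W).
\]
Apply Lemma~\ref{lem:monoid} to $(W,*)$ and the monoid $M=U^U$ of all maps $U\to U$. For each set $N$ that it returns, list the set $\{x\in X\mid x\cdot w_0\in N\}$.

Let $h$ be a surjective homomorphism and consider a map $c$ with $hc=\id_B$. For $x\in X$, let $\tau_x\in M$ be the map $u\mapsto f(h(x),u)$. For $w\in W$, put $\lambda(w)=h\circ w$. Then $\lambda(w_0)=\id_U$, and by induction $\lambda(w)\in M$ and $\lambda(x\cdot w)=\tau_x\lambda(w)$ for all $w\in W$. With the expression for $w$ chosen above, we get
\[
\lambda(w*w')=\tau_{x_1}\cdots\tau_{x_\ell}\lambda(w')=\lambda(w)\lambda(w').
\]
So $N=\lambda^{-1}(\id_U)$ is returned by Lemma~\ref{lem:monoid}. As $\lambda(x\cdot w_0)=\tau_x$, the corresponding subset of $X$ is $\{x\mid\tau_x=\id_U\}=h^{-1}(Z(U,f))$, as required.

The algebra $\alg B$ has a fixed finite number of actions. By the definition of $\nu_B$, the block $h(x)/\nu_B$ is determined by which of the sets $h^{-1}(Z(U,f))$ contain $x$. We go through all the ways of choosing one listed set for each action, of which there are polynomially many. Each choice determines at most one map $X\to B/\nu_B$, and we output those maps that are homomorphisms.

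(2) implies (3) trivially.

(3) implies (1). Suppose that $(a,b)\in\nu_B\setminus\alpha$. We use Section~\ref{sec:reductions} with $\rel A=\alg B$ and $\alg Q=\alg B/\nu_B$. The blocks of $\nu_B$ form a member of $\Fam$. Let $\rel I$ consist of $\graph(\alg B)$, with each element sorted by its block, and $n$ further elements of sort $a/\nu_B$ that occur in no constraint. Consider the $2^n$ maps that are the identity on $B$ and send the further elements into $\{a,b\}$. They belong to $\Sol(\rel I)$, are surjective, and are pairwise distinct modulo $\alpha$. Proposition~\ref{prop:realize} gives an algebra of size polynomial in $n$ with $2^n$ surjective homomorphisms to $\alg B$ that are pairwise distinct modulo $\alpha$. So (3) fails.
\end{proof}

\begin{example}\label{ex:quotient}
Let $\alg B$ be the algebra on $\{0,1,2\}$ with one binary operation, given by $2\circ1=1$ and $x\circ y=0$ for all other pairs. The partition $\{0,1\},\{2\}$ is a congruence. On each product of its blocks, $\circ$ is constant or is the second projection, so this congruence is $1$-bounded. The pair $(2,0)$ is active, with $u=1$ and $v=0$. Hence the congruence is $\nu_B$.

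The operation of $\alg B/\nu_B$ is constant. An $n$-element algebra with a constant operation therefore has $2^{n-1}-1$ surjective homomorphisms to $\alg B/\nu_B$. Nevertheless, by Theorem~\ref{thm:listing}, the surjective homomorphisms from any algebra to $\alg B$ induce only polynomially many homomorphisms to $\alg B/\nu_B$.
\end{example}

\section{The dichotomy}

Fix a structure $\rel A$. For a substructure $\rel B$ and $\alg Q=\alg B/\nu_B$, the family $T^B$ of blocks of $\nu_B$ belongs to $\Fam$. We write $\rel B^\flat$ for $(T^B)^\flat$ and identify its domain with $B$. Its relations are the blocks of $\nu_B$ and the restrictions of the relations of $\graph(\rel B)$ to products of blocks.

In Subsection~\ref{subsec:terminal} we single out the substructures that determine the complexity. They play the role that cores play in the relational theory. Subsections~\ref{subsec:tractable} and~\ref{subsec:hard} contain the algorithm and the hardness proof, and Subsection~\ref{subsec:consequences} draws the consequences.

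\subsection{Terminal substructures}\label{subsec:terminal}

\begin{definition}[Terminal substructure]
A homomorphism $\varphi\colon\rel B\to\rel C$ between substructures of $\rel A$ is \emph{admissible} if $\varphi(\nu_B)\subseteq\nu_C$. A substructure $\rel B$ is \emph{terminal} if, for every admissible $\varphi\colon\rel B\to\rel C$, there is an admissible $\psi\colon\rel C\to\rel B$ with $\psi\varphi=\id_B$.
\end{definition}

Compositions of admissible homomorphisms are admissible. Surjective homomorphisms are admissible by Lemma~\ref{lem:push} and Theorem~\ref{thm:nu}.

\begin{lemma}\label{lem:terminal}
Every substructure of $\rel A$ has an admissible homomorphism to a terminal substructure.
\end{lemma}
\begin{proof}
The existence of an admissible homomorphism is a quasi-order on the finite set of substructures. Choose a maximal equivalence class above the given substructure, and let $\rel B$ be a member of least size in this class.

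Let $\varphi\colon\rel B\to\rel C$ be admissible. By maximality there is an admissible $\psi\colon\rel C\to\rel B$. The endomorphism $\varepsilon=\psi\varphi$ is admissible as a map onto its image. So this image lies in the class of $\rel B$, and by minimality it is all of $\rel B$. Hence $\varepsilon^m=\id_B$ for some $m\geq1$, and $\varepsilon^{m-1}\psi$ is an admissible left inverse of $\varphi$.
\end{proof}

\begin{lemma}\label{lem:flat}
The structure $\rel B^\flat$ has a Siggers polymorphism if and only if there is a Siggers homomorphism $s\colon\rel B^{[4]}\to\rel B$ with $s(D^4)\subseteq D$ for every block $D$ of $\nu_B$.
\end{lemma}
\begin{proof}
Each coordinate of each relation of $\rel B^\flat$ is confined to one block. So whether a map $s\colon B^4\to B$ is a polymorphism of $\rel B^\flat$ depends only on its restriction to $B^{[4]}$. It is a polymorphism exactly when this restriction preserves the blocks and is a homomorphism $\graph(\rel B^{[4]})\to\graph(\rel B)$. This proves the forward implication.

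For the converse, extend $s$ by a fixed constant value outside $B^{[4]}$. Identity~\eqref{eq:siggers} then holds for all $a,r,e$, because $(a,r,e,a)\in B^{[4]}$ if and only if $(r,a,r,e)\in B^{[4]}$.
\end{proof}

\begin{lemma}\label{lem:criterion}
The following are equivalent:
\begin{enumerate}
\item for every substructure $\rel B$ of $\rel A$ there is a Siggers homomorphism $\rel B^{[4]}\to\rel A$;
\item for every terminal substructure $\rel B$ of $\rel A$, the structure $\rel B^\flat$ has a Siggers polymorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) implies (2). Let $\rel B$ be terminal, and let $s\colon\rel B^{[4]}\to\rel A$ be a Siggers homomorphism with image $\rel C$. The sets $D^4$, for $D$ a block of $\nu_B$, are the blocks of a congruence of $\rel B^{[4]}$. This congruence is bounded, because $\nu_B$ is bounded and terms are evaluated coordinatewise. By Lemma~\ref{lem:push}, each set $s(D^4)$ lies in a block of $\nu_C$.

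In particular, $\varphi(b)=s(b,b,b,b)$ defines an admissible homomorphism $\rel B\to\rel C$. Let $\psi$ be an admissible left inverse. Then $\psi s\colon\rel B^{[4]}\to\rel B$ is a Siggers homomorphism. The set $\psi s(D^4)$ lies in a block of $\nu_B$ and contains $\psi\varphi(D)=D$, so it equals $D$. Now apply Lemma~\ref{lem:flat}.

(2) implies (1). Given $\rel B$, take an admissible $\varphi\colon\rel B\to\rel C$ with $\rel C$ terminal. Applied coordinatewise, $\varphi$ gives a homomorphism $\rel B^{[4]}\to\rel C^{[4]}$. Compose it with the Siggers homomorphism $\rel C^{[4]}\to\rel C$ given by Lemma~\ref{lem:flat}.
\end{proof}

\subsection{Tractability}\label{subsec:tractable}

\begin{proposition}\label{prop:tractable}
If $\csp(\rel C^\flat)$ is in P for every terminal substructure $\rel C$ of $\rel A$, then $\csp(\rel A)$ is in P.
\end{proposition}
\begin{proof}
For each substructure $\rel B$, fix an admissible homomorphism $\varphi\colon\rel B\to\rel C$ with $\rel C$ terminal. It induces a map $\bar\varphi\colon B/\nu_B\to C/\nu_C$. On input $\rel X$, we do the following for each $\rel B$.
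\begin{itemize}
\item Compute the list of homomorphisms $g\colon\alg X\to\alg B/\nu_B$ given by Theorem~\ref{thm:listing}.
\item For each $g$ in the list, let $\rel I$ be $\graph(\rel X)$ sorted by $\bar\varphi g$. Test whether $\Hom_{T^C}(\rel I)$ is nonempty, using the algorithm for $\csp(\rel C^\flat)$.
\end{itemize}
We accept if one of the tests succeeds. This takes polynomial time.

Every member of $\Hom_{T^C}(\rel I)$ is a homomorphism $\rel X\to\rel A$, so acceptance is correct. Conversely, let $h\colon\rel X\to\rel A$ be a homomorphism with image $\rel B$. Then $g=h/\nu_B$ is in the list for $\rel B$, and $\varphi h$ shows that the test for $g$ succeeds.
\end{proof}

\subsection{Hardness}\label{subsec:hard}

\begin{proposition}\label{prop:hard}
If $\rel B$ is a terminal substructure of $\rel A$ and $\rel B^\flat$ has no Siggers polymorphism, then $\csp(\rel A)$ is NP-hard under polynomial-time many-one reductions.
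\end{proposition}
\begin{proof}
Put $\alg Q=\alg B/\nu_B$. By Theorem~\ref{thm:BZ} and~\eqref{eq:sorted}, it is NP-hard to decide whether a $\alg Q$-sorted instance $\rel I$ has $\Hom_{T^B}(\rel I)\neq\emptyset$. In this reduction, ill-sorted inputs are sent to a fixed sorted instance without a solution. By Lemma~\ref{lem:flat}, one such instance is $\graph(\rel B^{[4]})$, sorted by blocks, with each $(a,r,e,a)$ identified with $(r,a,r,e)$.

Given $\rel I$, let $\rel I'$ be the disjoint union of $\rel I$ and $\graph(\rel B)$, where each $b\in B$ has sort $b/\nu_B$. This instance is full. By Proposition~\ref{prop:realize}, it is enough to show that
\[
\Hom_{T^B}(\rel I)\neq\emptyset\quad\Longleftrightarrow\quad\Sol(\rel I')\neq\emptyset.
\]

A member of $\Hom_{T^B}(\rel I)$, extended by the identity on $B$, belongs to $\Sol(\rel I')$. Conversely, let $d\in\Hom_T(\rel I')$ for some $T\in\Fam$, and let $\rel C$ be the substructure of $\rel A$ on $\bigcup_qT_q$. The restriction $\varphi=d|_B$ is a homomorphism $\rel B\to\rel C$. It maps each block $D$ of $\nu_B$ into $T_D$, so it is admissible by (T2). Let $\psi\colon\rel C\to\rel B$ be an admissible left inverse of $\varphi$.

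Take $x\in I$ of sort $D$, and take $b\in D$. Both $d(x)$ and $\varphi(b)$ lie in $T_D$, so they are $\nu_C$-related. Hence $\psi d(x)$ is $\nu_B$-related to $\psi\varphi(b)=b$, that is, $\psi d(x)\in D$. Therefore $\psi d|_I\in\Hom_{T^B}(\rel I)$.
\end{proof}

\subsection{Consequences and examples}\label{subsec:consequences}

\dichotomy*

\begin{proof}
Suppose that the condition holds. By Lemma~\ref{lem:criterion} and Theorem~\ref{thm:BZ}, $\csp(\rel C^\flat)$ is in P for every terminal $\rel C$, and Proposition~\ref{prop:tractable} applies. If the condition fails, then Lemma~\ref{lem:criterion} gives a terminal substructure to which Proposition~\ref{prop:hard} applies.
\end{proof}

\begin{example}
We recover the two-element dichotomy of~\cite[Theorem~1.2]{BDM}. Let $A=\{0,1\}$. One-element substructures always satisfy the condition of Theorem~\ref{thm:dichotomy}. If every operation of $\rel A$ depends on at most one variable, then $\nu_A=1_A$, and the condition says that $\graph(\rel A)$ has a Siggers polymorphism. Otherwise one of $\wedge$, $\vee$, and addition modulo $2$ is a polynomial operation~\cite[Lemma~4.8]{HM}. Each of them makes $(0,1)$ or $(1,0)$ active. So $\nu_A=0_A$, and $\csp(\rel A)$ is in P.
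\end{example}

\invariantthm*

\begin{proof}
We start from an example in~\cite[Section~4.5]{BDM}. Let $\rel A=(\{0,1,2\};f,\neq)$, where $f(2,0)=2$ and $f(x,y)=y$ for all other pairs. Let $\rel A'$ be its expansion by the ternary relation $N$ of all nonconstant triples. A triple $(x,y,z)$ is in $N$ if and only if there are pairwise distinct $x',y',z'$ with $x\neq x'$, $y\neq y'$, and $z\neq z'$. Thus every polymorphism of $\neq$ preserves $N$, and the two relational reducts have the same polymorphisms.

The tractability of $\csp(\rel A)$ is shown in~\cite{BDM}; we check it with Theorem~\ref{thm:dichotomy}. The pairs $(0,2)$ and $(1,2)$ are active, as witnessed by $f$, $u=0$, and $v=2$. The polynomial $f(2,\cdot)$ sends $(0,1)$ to $(2,1)$. So $\nu_B=0_B$ for $B=A$, and likewise for $B=\{0,2\}$ and for the singletons. On $\{0,1\}$ and on $\{1,2\}$, the operation $f$ is a projection, and the majority of the last three arguments is a Siggers homomorphism.

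Now let $\rel B$ be the substructure of $\rel A'$ on $\{0,1\}$, so that $\rel B^{[4]}=\rel B^4$. The image of a homomorphism $\rel B^4\to\rel A'$ satisfies $f(x,y)=y$, so it lies in $\{0,1\}$ or in $\{1,2\}$. A Siggers homomorphism would therefore give a Siggers polymorphism of the Boolean not-all-equal relation. The polymorphisms of that relation are the projections and their negations, and none of them satisfies~\eqref{eq:siggers}. So $\csp(\rel A')$ is NP-complete.
\end{proof}

\section{Counting homomorphisms}

Fix $\rel A$. Let $\mathcal Q$ be a finite set that contains, up to isomorphism, every algebra in the signature of $\alg A$ with at most $|A|$ elements. For $\alg Q\in\mathcal Q$, let $\#\Sol_{\alg Q}$ be the problem of computing $|\Sol(\rel I)|$ for a given full $\alg Q$-sorted instance $\rel I$. All reductions in this section are polynomial-time Turing reductions.

\begin{lemma}\label{lem:count-sorted}
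Each problem $\#\Sol_{\alg Q}$ reduces to $\#\csp(\rel A)$. Conversely, $\#\csp(\rel A)$ can be solved in polynomial time with oracles for the problems $\#\Sol_{\alg Q}$, $\alg Q\in\mathcal Q$.
\end{lemma}
\begin{proof}
The first claim is Proposition~\ref{prop:realize}. For the second, let $\rel X$ be an input. For $h\in\Hom(\rel X,\rel A)$ with image $\rel B$, let $\theta_h$ be the kernel of $h/\nu_B$.

Apply Theorem~\ref{thm:listing} to every subalgebra $\alg B$ of $\alg A$, with $\alpha=\nu_B$. Let $\Theta$ be the set of congruences of $\alg X$ that contain the kernel of some listed homomorphism. These kernels have at most $|A|$ blocks, so each lies below a bounded number of congruences. Hence $\Theta$ can be computed in polynomial time. It contains every $\theta_h$.

For $\theta\in\Theta$, let $n(\theta)$ be the number of homomorphisms $h\colon\rel X\to\rel A$ with $\theta_h=\theta$. Put $\alg Q=\alg X/\theta$, and let $\rel I_\theta$ be $\graph(\rel X)$ sorted by the quotient map. For a homomorphism $h$, the images under $h$ of the $\theta$-blocks form a family $T^h$ that satisfies (T1). It satisfies (T2) exactly when $\theta\subseteq\theta_h$. Since $\Fam$ is closed downwards, $h\in\Sol(\rel I_\theta)$ if and only if $T^h\in\Fam$. Therefore
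\[
|\Sol(\rel I_\theta)|=\sum_{\theta'\in\Theta,\ \theta'\supseteq\theta}n(\theta').
\]
The oracles give the left-hand sides. We solve for the numbers $n(\theta)$ from the largest congruences downwards, and return their sum.
\end{proof}

The next lemma separates the terms of a linear combination of homomorphism counts by interpolation. This is a known method, which goes back to Lov\'asz~\cite{Lovasz}; see~\cite{CCD} for its use with graphs as targets.

\begin{lemma}\label{lem:count-relational}
From $\rel A$ and $\alg Q$ one can compute a set $\mathcal S_{\alg Q}\subseteq\Fam$ with the following properties. The problem $\#\Sol_{\alg Q}$ can be solved in polynomial time with oracles for the problems $\#\csp(T^\flat)$, $T\in\mathcal S_{\alg Q}$, and each of these problems reduces to $\#\Sol_{\alg Q}$.
\end{lemma}
\begin{proof}
Write $n_T(\rel I)=|\Hom_T(\rel I)|$. Let $\rel I$ be full. An intersection of sets $\Hom_T(\rel I)$ consists of the solutions with values in the componentwise intersection of the families $T$. If some component of that intersection is empty, there are no such solutions. Otherwise the intersection of the families belongs to $\Fam$, by downward closure. By inclusion--exclusion, $|\Sol(\rel I)|$ is thus an integer linear combination of the numbers $n_T(\rel I)$, with computable coefficients that do not depend on $\rel I$.

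Collect the terms for which the structures $T^\flat$ are isomorphic, and discard those whose total coefficient is zero. We obtain a set $\mathcal S_{\alg Q}$ and nonzero integers $c_T$ such that
\begin{equation}\label{eq:combination}
|\Sol(\rel I)|=\sum_{T\in\mathcal S_{\alg Q}}c_T\,n_T(\rel I)\qquad\text{for all full }\rel I.
\end{equation}
This proves the first claim.

By Lov\'asz's theorem~\cite{Lovasz}, two finite relational structures are isomorphic if they receive the same number of homomorphisms from every finite structure. The function $n_T$ on all sorted instances determines the numbers $|T_q|$, and hence, by~\eqref{eq:sorted}, all homomorphism counts into $T^\flat$. So the functions $n_T$ for $T\in\mathcal S_{\alg Q}$ are pairwise distinct. They are multiplicative with respect to disjoint union.

Fix $T\in\mathcal S_{\alg Q}$. For each $T'\in\mathcal S_{\alg Q}\setminus\{T\}$, choose a sorted instance $\rel K_{T'}$ on which $n_T$ and $n_{T'}$ differ. Let $\rel E$ have one element of each sort and no constraints. For $S\in\mathcal S_{\alg Q}$, put
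\[
z(S)=n_S(\rel E)\prod_{T'\in\mathcal S_{\alg Q}\setminus\{T\}}\bigl(n_S(\rel K_{T'})-n_{T'}(\rel K_{T'})\bigr).
\]
Then $z(T)\neq0$, and $z(S)=0$ for $S\neq T$. Expanding the product gives $z(S)=\sum_iz_i\,n_S(\rel L_i)$, where the integers $z_i$ and the instances $\rel L_i$ do not depend on $S$. Each $\rel L_i$ is a disjoint union of $\rel E$ and some of the $\rel K_{T'}$, so it is full. By~\eqref{eq:combination}, every sorted instance $\rel I$ satisfies
\[
\sum_iz_i\,|\Sol(\rel I\sqcup\rel L_i)|=\sum_{S\in\mathcal S_{\alg Q}}c_S\,z(S)\,n_S(\rel I)=c_T\,z(T)\,n_T(\rel I).
\]
So a bounded number of oracle calls determines $n_T(\rel I)$. By~\eqref{eq:sorted}, this solves $\#\csp(T^\flat)$.
\end{proof}

\countingthm*

\begin{proof}
Consider the relational structures $T^\flat$ with $\alg Q\in\mathcal Q$ and $T\in\mathcal S_{\alg Q}$. There are finitely many of them, and they can be computed from $\rel A$. Our condition is that all of them satisfy the condition of Theorem~\ref{thm:BDR}. If they do, then $\#\csp(\rel A)$ is in FP by Lemmas~\ref{lem:count-sorted} and~\ref{lem:count-relational}. If one of them does not, then its counting problem is \#P-complete, and it reduces to $\#\csp(\rel A)$ by the same lemmas.
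\end{proof}

\section{Open problems}

Our results do not address the questions on bounded width raised in~\cite{BDM}. The algorithm of Proposition~\ref{prop:tractable} tries all values on a generating set of logarithmic size, and we do not know when local consistency can replace this step. Can bounded width be characterized in terms of the structures $\rel B^\flat$ and the actions of the substructures $\rel B$?

The condition in Theorem~\ref{thm:counting} is less explicit than the one in Theorem~\ref{thm:dichotomy}, because terms may cancel in~\eqref{eq:combination}. Does it have a direct algebraic description?

Finally, the condition in Theorem~\ref{thm:dichotomy} quantifies over all substructures. What is the exact complexity of deciding it for a given structure $\rel A$?

\end{document}
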